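# The sharp dispersive estimate for the repulsive Coulomb Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constants, the $L^{p'}\to L^p$ norm of the Schrödinger group of $-\Delta+Z/|x|$, $Z>0$, for all times, all $2\le p\le\infty$ and all dimensions $n\ge2$. We do the same on the half-line for every angular momentum $l\ge-1/2$. The free decay rate fails for every $p>2$. The true $L^1\to L^\infty$ rate is $|t|^{-n/2+1/18}$, which is $|t|^{-13/9}$ in $\mathbb R^3$. The loss comes from a fold caustic, and we prove a pointwise kernel bound that locates it. We also show that a loss occurs for every repulsive tail $Z|x|^{-\mu}$, $0<\mu<2$, whatever the local part of the potential and the boundary conditions.

## 1. Introduction

### 1.1. Previous results

The free dispersive estimate in dimension $n$ is
$$\|e^{-itH}P_c(H)\|_{L^1\to L^\infty}\lesssim |t|^{-n/2}.\tag{1.1}$$
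It is known for large classes of rapidly decaying potentials [JSS, BG] and for repulsive inverse-square potentials in $\mathbb R^3$ [FFFP].

For the spherical operators $-\partial_x^2+l(l+1)x^{-2}$ on the half-line, Kovařík and Truc [KT] proved (1.1) with the Friedrichs boundary condition. Kostenko, Teschl and Toloza [KTT] added short-range perturbations, and Holzleitner, Kostenko and Teschl [HKT] determined the effect of the boundary condition. This theory excludes the basic spherical potential of quantum mechanics, the Coulomb potential.

The best previous results for Coulomb potentials are the following.

* **Attractive case.** Gao, Jia and Zhang [GJZ] proved the sharp bound $|t|^{-3/2}+|Z||t|^{-1}$ in $\mathbb R^3$. Hoshiya and Taira [HT1] proved (1.1) on $\mathbb R$ for smooth negative Coulomb-like potentials.
* **Repulsive case.** Mizutani [M] proved Strichartz estimates without loss. Black, Toprak, Vergara and Zou [BTVZ] proved (1.1) for *radial* data in $\mathbb R^3$ and $|t|\ge1$, leaving the extension to general data for later work.

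In the repulsive case no loss seems to have been expected. In [HT1, §1.4] a heuristic argument for (1.1) is given for $-\partial_x^2+Z\langle x\rangle^{-\mu}$, and its justification is posed as a problem. In [HT2, §1.4] it is suggested that the wave operators for such potentials, with $1<\mu<2$, might be bounded on $L^p$.

We solve the repulsive Coulomb problem for general data, and the answer is different from (1.1).

### 1.2. New results

We treat two settings together.

* **Euclidean:** $n\ge2$, $X=\mathbb R^n\setminus\{0\}$, $H_0=-\Delta$ on $L^2(\mathbb R^n)$, and $\nu=(n-3)/2$.
* **Half-line:** $n=1$, $X=(0,\infty)$, $l\ge-1/2$, $H_0$ is the Friedrichs realization of $-\partial_x^2+l(l+1)x^{-2}$, and $\nu=2l+1$.

In both cases $1/|x|$ is infinitesimally form bounded with respect to $H_0$. We define $H_Z=H_0+Z/|x|$ as a form sum. Unless stated otherwise, implicit constants depend only on $n$, $l$ and the number of derivatives taken.

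**Theorem 1.** *For all $Z>0$, $t\ne0$ and $2\le p\le\infty$,*
$$\|e^{-itH_Z}\|_{L^{p'}\to L^p}\asymp\Big(|t|^{-n/2}\,(1+Z^2|t|)^{1/18}\Big)^{1-2/p}.$$

Thus the exact long-time $L^1\to L^\infty$ rate is $|t|^{-13/9}$ in $\mathbb R^3$ and $|t|^{-4/9}$ on the half-line.

The upper bound follows from a pointwise estimate. For $x,y\in X$ put
$$\sigma=|x|+|y|,\qquad \rho=\sqrt{2(|x||y|+x\cdot y)}.$$
Then $\sigma^2-\rho^2=|x-y|^2$ and $\rho^2\le4|x||y|$.

**Theorem 2.** *For $Z>0$ and $t\neq0$, the operator $e^{-itH_Z}$ has a continuous kernel $K_t$ on $X\times X$. There is a number $\rho_c=\rho_c(Z,|t|,\sigma)>0$ with*
$$\rho_c^3\lesssim Zt^2,\qquad \sigma\rho_c^2\lesssim Zt^2,\tag{1.2}$$
*such that*
$$|K_t(x,y)|\lesssim |t|^{-n/2}\left(1+\min\left\{\Big(\frac{\rho_c^2}{|t|}\Big)^{1/6},\ \Big|\frac{\rho}{\rho_c}-1\Big|^{-1/4}\right\}\right).\tag{1.3}$$

The loss is therefore confined to a neighbourhood of the caustic $\rho=\rho_c$. A small weight, or a little angular integrability, removes it.

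**Corollary 3.** *Let $Z>0$ and $t\neq0$.*

*(a) We have $\|e^{-itH_Z}f\|_\infty\lesssim|t|^{-n/2}\,\|(1+Z|x|)^{1/12}f\|_1$. The exponent $1/12$ cannot be lowered.*

*(b) Let $q>4/3$ if $n\ge3$, and $q>2$ if $n=2$. Then*
$$\|e^{-itH_Z}f\|_\infty\lesssim_q|t|^{-n/2}\int_0^\infty\|f(r\,\cdot)\|_{L^q(S^{n-1})}\,r^{n-1}dr.$$

For radial $f$ and $n=3$, part (b) gives the main theorem of [BTVZ].

The lower bound does not use the special structure of the Coulomb problem.

**Theorem 4.** *Let $n\ge1$, $Z>0$ and $0<\mu<2$. Let $\Omega\subset\mathbb R^n$ be an open set containing $\Omega_0=\{x_1>R_0\}$ for some $R_0>0$. Let $H$ be any self-adjoint operator in $L^2(\Omega)$ that extends $(-\Delta+V)|_{C_c^\infty(\Omega_0)}$, where*
$$V(x)=Z|x|^{-\mu}+o(|x|^{-1-\mu/2}),\qquad|x|\to\infty .$$
*Put $P=\mathbf 1_{(0,\infty)}(H)$. There are $c,t_0>0$, depending on $H$, such that for $|t|\ge t_0$ and $2\le p\le\infty$,*
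$$\|e^{-itH}P\|_{L^{p'}\to L^p}\ge c\,|t|^{-(n/2-\kappa)(1-2/p)},\qquad \kappa=\frac{2-\mu}{6(2+\mu)}.$$

Theorem 4 has three immediate consequences.

1. It applies to $-\partial_x^2+l(l+1)x^{-2}+Z/x$ with every self-adjoint boundary condition at $0$. No boundary condition restores the rate $|t|^{-1/2}$.
2. It applies to $-\Delta+Z\langle x\rangle^{-\mu}$ on $\mathbb R^n$. Hence the estimate proposed in [HT1, §1.4] is false for every $\mu\in(0,2)$.
3. For the same operator with $1<\mu<2$, the wave operators $W_\pm$ are unbounded on $L^p$ for every $p>2$. Indeed, $e^{-itH}P=W_\pm e^{it\Delta}W_\pm^*$, so boundedness would give the free $L^{p'}\to L^p$ rate. This answers the question in [HT2, §1.4] negatively for $p>2$.

The matching upper bound is proved here only for the operators $H_Z$.

### 1.3. Method

At distances $|x|\sim t^{2/3}$ the Coulomb evolution is semiclassical, with parameter $h\sim t^{-1/3}$. Trajectories turned back by the potential have conjugate points, and a fold caustic costs a factor $h^{-1/6}\sim t^{1/18}$. Losses caused by focusing are known in other geometries [ILP, JZ].

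The variables $\sigma,\rho$ go back to Lambert's theorem and to Hostler's formula for the Coulomb Green function [Ho], which is also the starting point of [GJZ]. Our formula (2.3) is a time-dependent form of Hostler's representation, and we prove it directly. Its coordinates are chosen so that one of the two integrations can be carried out uniformly in all parameters (§3). The remaining phase has exactly one inflection point, and this point is nondegenerate (§4).

The lower bound (§5) uses Gaussian wave packets as in [Ha], squeezed to the Airy scale $h^{2/3}$.

## 2. A formula for the propagator

Define
$$\mathcal L(v,w)=\int_0^\infty\frac{d\theta}{v+w\cosh\theta}.$$
This function is holomorphic and homogeneous of degree $-1$ on the set where $v$ and $w$ lie in a common open half-plane bounded by a line through $0$. If $\operatorname{Re}(e^{-i\phi}v)\ge\alpha>0$ and $\operatorname{Re}(e^{-i\phi}w)\ge\beta>0$ for some real $\phi$, then
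$$|\mathcal L(v,w)|\le\int_0^\infty\frac{d\theta}{\alpha+\beta e^\theta/2}=\frac1\alpha\log\Big(1+\frac{2\alpha}\beta\Big).\tag{2.1}$$
Moreover,
$$(w^2\partial_v+vw\,\partial_w)\mathcal L=-\int_0^\infty\partial_\theta\Big(\frac{w\sinh\theta}{v+w\cosh\theta}\Big)d\theta=-1.\tag{2.2}$$

Let $I_\nu$, $J_\nu$ be the usual Bessel functions, and put
$$\mathcal I(z)=z^{(3-n)/2}I_\nu(z),\qquad\mathcal J(z)=z^{(3-n)/2}J_\nu(z).$$
For $n\ge2$ these are entire functions of $z^2$ and are $O(e^{|z|})$. For $n=1$ they are $O(|z|e^{|z|})$. Also $\mathcal I\ge0$ on $[0,\infty)$.

**Proposition 5.** *For $Z\ge0$, $\tau>0$ and any $\gamma>0$, the kernel of $e^{-\tau H_Z}$ is*
$$k_\tau(x,y)=\frac{-i}{(2\pi)^{(n+1)/2}}\int_0^\infty\!\!\int_{\gamma-i\infty}^{\gamma+i\infty}e^{\tau(\xi^2-\omega^2)-\sigma\xi-Z\mathcal L(\xi,\omega)}\,\mathcal I(\rho\omega)\,\omega^{n-2}\,d\xi\,d\omega.\tag{2.3}$$

*Proof.* Put $M=e^{-Z\mathcal L(\xi,\omega)}$. Since $\operatorname{Re}\mathcal L>0$, we have $|M|\le1$. So the integral converges absolutely, is independent of $\gamma$, and may be differentiated in $\tau$ and $x$.

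*Step 1: the case $Z=0$.* The $\xi$-integral is Gaussian. For the $\omega$-integral we use [DLMF, §10.43]:
$$\int_0^\infty\omega^{\nu+1}I_\nu(\rho\omega)e^{-\tau\omega^2}d\omega=\frac{\rho^\nu e^{\rho^2/4\tau}}{(2\tau)^{\nu+1}},\qquad
\int_0^\infty I_\nu(\rho\omega)e^{-\tau\omega^2}d\omega=\frac{\sqrt\pi\,e^{\rho^2/8\tau}}{2\sqrt\tau}I_{\nu/2}\Big(\frac{\rho^2}{8\tau}\Big).$$
Thus for $Z=0$ the right side of (2.3) equals
$$k^0_\tau=(4\pi\tau)^{-n/2}e^{-|x-y|^2/4\tau}\quad(n\ge2),\qquad k^0_\tau=\frac{\sqrt{xy}}{2\tau}e^{-(x^2+y^2)/4\tau}I_{l+1/2}\Big(\frac{xy}{2\tau}\Big)\quad(n=1).$$
These are the classical heat kernels of $H_0$.

*Step 2: the heat equation.* In this step $H_0$ denotes the differential expression in $x$. Where $\rho>0$,
$$|\nabla\sigma|^2=1,\quad\Delta\sigma=\frac{n-1}{|x|},\quad 2\nabla\sigma\cdot\nabla\rho=\frac\rho{|x|},\quad|\nabla\rho|^2=\frac{|y|}{|x|},\quad\Delta\rho=\frac{n-2}{\rho}\frac{|y|}{|x|}.$$
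Let $g=0$ for $n\ge2$ and $g=l(l+1)$ for $n=1$. On functions of $(\sigma,\rho)$ we obtain
$$-H_0=\partial_\sigma^2+\frac1{|x|}(\rho\partial_\rho+n-1)\partial_\sigma+\frac{|y|}{|x|}\Big(\partial_\rho^2+\frac{n-2}\rho\partial_\rho-\frac{4g}{\rho^2}\Big).$$
Let $E=e^{-\sigma\xi}\mathcal I(\rho\omega)$. By Bessel's equation, the last bracket acts on $E$ as multiplication by $\omega^2$. Since $|y|/|x|=\sigma/|x|-1$ and $\rho\partial_\rho E=\omega\partial_\omega E$,
$$-\omega^{n-2}H_0E=\omega^{n-2}(\xi^2-\omega^2)E-\frac1{|x|}\Big(\partial_\xi(\omega^nE)+\partial_\omega(\xi\omega^{n-1}E)\Big).$$
This also holds where $\rho=0$, because $E$ is smooth in $x\in X$.

Multiply by $F=e^{\tau(\xi^2-\omega^2)}M$ and integrate by parts. There is no boundary term at $\omega=0$, since $\omega^{n-1}\mathcal I(\rho\omega)\to0$. The vector field $Y=\omega^2\partial_\xi+\xi\omega\partial_\omega$ annihilates $\xi^2-\omega^2$, so (2.2) gives $YF=ZF$. Hence
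$$-H_0k_\tau=\partial_\tau k_\tau+\frac Z{|x|}k_\tau .$$

*Step 3: the initial value.* Take $\gamma=\sigma/2\tau$ and $\xi=\gamma+is$. Then $\tau\xi^2-\sigma\xi=-\sigma^2/4\tau-\tau s^2$. So (2.3) is the integral of $M$ against a positive measure of total mass $k_\tau^0$, and $|k_\tau|\le k^0_\tau$.

For $\omega\ge1$ use $|M-1|\le Z|\mathcal L|$ and (2.1). For $\omega\le1$ use $|M-1|\le2$ and $\rho\le\sigma$. This gives
$$|k_\tau-k_\tau^0|\le\frac{Z\log(1+2\gamma)}{\gamma}\,k_\tau^0+C\tau^{-1/2}e^{2\sigma-\sigma^2/4\tau}.$$
Let $f\in C_c^\infty(X)$ and $u(\tau,x)=\int k_\tau(x,y)f(y)\,dy$. For $y\in\operatorname{supp}f$ we have $\sigma\ge|x|+c_f$ with $c_f>0$. Therefore $u(\tau)-e^{-\tau H_0}f\to0$ in $L^2$ as $\tau\to0$, and so $u(\tau)\to f$.

*Step 4: uniqueness.* Let $d=u-e^{-\tau H_Z}f$. It solves the heat equation of Step 2 on $(0,\infty)\times X$, hence is smooth there, and $\|d(\tau)\|_2\to0$ as $\tau\to0$.

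The Trotter product formula for form sums gives $|e^{-\tau H_Z}f|\le e^{-\tau H_0}|f|$, so $|d|\le2e^{-\tau H_0}|f|$. Consequently, uniformly in $\tau$, the function $d$ is bounded in $L^2$, is bounded pointwise if $n\ge2$, and is $O(\sqrt x)$ near $0$ if $n=1$. For the last claim use $I_{l+1/2}(z)\le e^z$.

The quadratic form of $H_Z$ is nonnegative. Hence, for real Lipschitz $\chi$ with compact support in $X$,
$$\partial_\tau\|\chi d\|_2^2\le2\|d\,\nabla\chi\|_2^2 .$$
For small $\delta>0$ choose $\chi=0$ on $|x|\le\delta^2$ and $\chi=\log(|x|/\delta^2)/\log(1/\delta)$ on $\delta^2\le|x|\le\delta$. Let $\chi=1$ on $\delta\le|x|\le1/\delta$, and let it decrease linearly to $0$ at $|x|=2/\delta$. The right side is then $O(1/\log(1/\delta))$, uniformly in $\tau$. Integrating in $\tau$ and letting $\delta\to0$ gives $d=0$. ∎

We now pass to real time. Put
$$\Phi(v,w)=\sigma v-v^2-Z\mathcal L(v,w),\qquad G(w)=\int_{b+e^{-i\pi/4}\mathbb R}e^{i\Phi(v,w)}dv\qquad(b>0).$$
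The factor $e^{-iv^2}$ has Gaussian decay on this line. By (2.1) with $\phi=\pi/4$, the function $G$ is holomorphic for $-\pi/4<\arg w<3\pi/4$. By Cauchy's theorem it is independent of $b$.

**Proposition 6.** *Let $Z,t>0$. Then $e^{-itH_Z}$ has a continuous kernel $K_t^Z$ on $X\times X$, and*
$$K^Z_t(x,y)=t^{-n/2}K_1^{Z\sqrt t}(x/\sqrt t,y/\sqrt t),\tag{2.4}$$
$$K_1^Z(x,y)=c_0\lim_{\varepsilon\downarrow0}\int_0^\infty e^{(i-\varepsilon)w^2}\,G(w)\,\mathcal J(\rho w)\,w^{n-2}dw,\qquad|c_0|=(2\pi)^{-(n+1)/2}.\tag{2.5}$$

*Proof.* Rescaling $\xi$ and $\omega$ in (2.3) gives
$$k_\tau=\frac{-i\,\tau^{-n/2}}{(2\pi)^{(n+1)/2}}\int_0^\infty\!\!\int_{\gamma-i\infty}^{\gamma+i\infty}e^{\xi^2-\omega^2-\sigma\xi/\sqrt\tau-Z\sqrt\tau\mathcal L(\xi,\omega)}\,\mathcal I\Big(\frac{\rho\omega}{\sqrt\tau}\Big)\omega^{n-2}\,d\xi\,d\omega .$$
If $\tau$ is complex and $\gamma\ge2Z|\tau|^{1/2}$, then (2.1) gives $|e^{-Z\sqrt\tau\mathcal L}|\le(1+2\gamma/\omega)^{1/2}$. So $k_\tau$ extends holomorphically to $\tau\in\mathbb C\setminus(-\infty,0]$, and the extension is continuous in $(\tau,x,y)$.

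For $f_1,f_2\in C_c^\infty(X)$, the function $\langle f_1,e^{-\tau H_Z}f_2\rangle$ is holomorphic in $\operatorname{Re}\tau>0$ and continuous up to the boundary. Hence $K_t^Z=k_{it}$, and (2.4) follows.

Take $\tau=i$ and substitute $v=e^{i\pi/4}\xi$, $w=e^{i\pi/4}\omega$. Since $\mathcal I(-iz)$ is a unimodular constant times $\mathcal J(z)$,
$$K_1^Z=c_0\int_0^{e^{i\pi/4}\infty}e^{iw^2}G(w)\mathcal J(\rho w)w^{n-2}dw .$$
By dominated convergence we may insert the factor $e^{-\varepsilon w^2}$, $0<\varepsilon\le1$, and take the limit $\varepsilon\to0$.

In the sector $0\le\arg w\le\pi/4$ we have $|e^{(i-\varepsilon)w^2}|\le e^{-\varepsilon|w|^2}$. Taking $b=3Z$ and using (2.1), we also have $|G(w)|\le C_{\sigma,Z}(1+|w|^{-1/2})$ there. So the ray can be rotated to the positive real axis, which gives (2.5). ∎

## 3. The inner integral

Fix $Z,\sigma>0$ and let $w>0$. All constants in this section are independent of $Z$, $\sigma$ and $w$. Integrals without limits are over $\theta\in(0,\infty)$, and $D=w\,d/dw$.

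The function
$$\partial_v\Phi=\sigma-2v+Z\int(v+w\cosh\theta)^{-2}$$
has negative derivative for $v>0$, is positive at $v=\sigma/2$, and tends to $-\infty$. It therefore has a unique positive zero $v=v(w)>\sigma/2$, which is smooth in $w$. Put
$$A=v(w)+w\cosh\theta,\qquad\psi(w)=\Phi(v(w),w).$$
Primes denote derivatives in $w$. Since $A\ge v$,
$$Z\int A^{-2}=2v-\sigma\le2v,\qquad Z\int A^{-3}\le2.\tag{3.1}$$
The second inequality is the source of all the uniformity below.

**Lemma 7.**

*(a) $G(w)=e^{i\psi(w)}a(w)$, where $|D^ja|\lesssim1$ for all $j\ge0$.*

*(b) $|D^j\psi'|\lesssim\psi'$ for all $j\ge0$, and*
$$-w^2\psi''\asymp w\psi'\asymp \frac{Z}{v+w}.$$

*(c) At every point where $\psi''\ge-3$, we have $w^2\psi'''\asymp\psi'$. In particular $\psi'''>0$ there.*

*Proof.* Differentiating the identity in (3.1) gives
$$v'=-Z\int A'A^{-3},\qquad\text{that is,}\qquad\Big(1+Z\int A^{-3}\Big)v'=-Z\int A^{-3}\cosh\theta .\tag{3.2}$$
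Since $w\cosh\theta\le A$, it follows that $-2v\le wv'<0$.

More generally,
$$|D^jv|\lesssim v,\qquad|D^jA|\lesssim A.\tag{3.3}$$
We prove this by induction on $j$. Apply $D^j$ to the identity in (3.1), and use $D^jA=D^jv+w\cosh\theta$ together with the bounds of lower order. The result is
$$2\Big(1+Z\int A^{-3}\Big)D^jv=O\Big(Z\int A^{-2}\Big)=O(v),$$
which gives (3.3).

(a) In the definition of $G$ take $b=v(w)$, and write the integration variable as $v+\zeta$ with $\zeta=e^{-i\pi/4}s$. We have the exact identity
$$\frac1{A+\zeta}-\frac1A+\frac\zeta{A^2}=\frac{\zeta^2}{A^2(A+\zeta)}.$$
Together with (3.1), it gives
$$i\Phi(v+\zeta,w)=i\psi(w)-s^2Q,\qquad Q=1+Z\int\frac1{A^2(A+\zeta)}.$$
Write $\zeta/A=(1-i)u$ with $u$ real. Then $|A+\zeta|\ge A/\sqrt2$, and
$$\operatorname{Re}\frac A{A+\zeta}=\frac{1+u}{(1+u)^2+u^2}\ge-\frac14,$$
because $2u^2+6u+5>0$. By (3.1), $\operatorname{Re}Q\ge1/2$. By (3.3) and (3.1), $|D^jQ|\lesssim1$ uniformly in $s$. Hence
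$$a(w)=e^{-i\pi/4}\int_{\mathbb R}e^{-s^2Q}ds$$
has the stated bounds.

(b) Since $\partial_v\Phi=0$ at $v(w)$,
$$\psi'=Z\int A^{-2}\cosh\theta .$$
So (3.3) gives $|D^j\psi'|\lesssim\psi'$. Differentiate twice more, using $\cosh\theta=A'-v'$, $A''=v''$ and (3.2). The terms containing $v''$ cancel, and we obtain
$$\psi''=-2(v')^2-2Z\int(A')^2A^{-3},\qquad\psi'''=6Z\int(A')^3A^{-4}.\tag{3.4}$$

The substitution $u=we^\theta$ gives the upper bound
$$w\psi'\le Z\int_w^\infty\frac{du}{(v+u/2)^2}\le\frac{4Z}{v+w}.$$

For lower bounds, let
$$\Sigma=\{\theta>0:\ 4(v+w)\le w\cosh\theta\le8(v+w)\}.$$
Its length is at least $\log2$, since $(\log\cosh)'\le1$. Because $|wv'|\le2v$, on $\Sigma$ we have
$$A\asymp w\cosh\theta\asymp wA'\asymp v+w.$$
Restricting the integrals to $\Sigma$ shows that $w\psi'$ and $-w^2\psi''$ are both $\gtrsim Z/(v+w)$. Since $|w\psi''|\lesssim\psi'$, this proves (b).

(c) By (3.2), the Cauchy–Schwarz inequality and (3.1),
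$$(v')^2\le2Z\int(A')^2A^{-3}.$$
Hence $-\psi''\ge3(v')^2$ by (3.4). If $\psi''\ge-3$, then $|v'|\le1$, and so $A'=v'+\cosh\theta\ge0$ for every $\theta$.

The integrand of $\psi'''$ in (3.4) is therefore nonnegative. Restricting it to $\Sigma$ gives $w^3\psi'''\gtrsim Z/(v+w)\asymp w\psi'$. The reverse inequality is contained in (b). ∎

## 4. Proof of Theorem 2

Since $K_{-t}=\overline{K_t}$, the scaling (2.4) reduces the proof to $t=1$. By Proposition 6 and Lemma 7(a), we must bound, uniformly in $\varepsilon$,
$$\int_0^\infty e^{i\Theta(w)}\,a(w)\,e^{-\varepsilon w^2}\,\mathcal J(\rho w)\,w^{n-2}dw,\qquad\Theta(w)=w^2+\psi(w).\tag{4.1}$$

We use van der Corput's lemma [S, Ch. VIII, §1.2] in the following form. Let $\varphi$ be real and smooth with $|\varphi^{(k)}|\ge\lambda$ on an interval $J$. Assume either $k\ge2$, or $k=1$ and $\varphi'$ monotone. Then
$$\Big|\int_Je^{i\varphi}b\Big|\le C_k\lambda^{-1/k}\big(\|b\|_\infty+\|b'\|_1\big).\tag{4.2}$$

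### 4.1. The phase

By Lemma 7(b),
$$\Theta'\ge2w,\qquad|D^j\Theta'|\lesssim\Theta',\qquad w^{c}\psi'(w)\text{ is decreasing for an absolute constant }c>0.\tag{4.3}$$
Since $-\psi''\asymp\psi'/w$, it follows that $\Theta''\to-\infty$ as $w\to0$ and $\Theta''\to2$ as $w\to\infty$.

By Lemma 7(c), $\Theta'''>0$ wherever $\Theta''\ge-1$. So $\Theta''$ is strictly increasing from the first point at which it reaches $-1$. Therefore
$$I=\{w:|\Theta''(w)|\le1\}=[w_-,w_+]$$
is a compact interval, and it contains the unique zero $w_0$ of $\Theta''$. Define
$$\rho_0=\rho_0(Z,\sigma)=\Theta'(w_0)=\min\Theta' .$$

On $I$ we have $1\le-\psi''\le3$, hence $\psi'\asymp w$. In particular $w_+\lesssim\psi'(w_+)\le\psi'(w_-)\lesssim w_-$. With Lemma 7(c) this gives
$$w\asymp\Theta'(w)\asymp\rho_0,\qquad\Theta'''(w)\asymp1/\rho_0\qquad(w\in I).\tag{4.4}$$

Outside $I$ we have $|\Theta''|\ge1$ and $|\psi''|\le3|\Theta''|$. Hence
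$$|\Theta''(w)|\gtrsim1+|\psi''(w)|\asymp\Theta'(w)/w\qquad(w\notin I).\tag{4.5}$$

Finally, Lemma 7(b) at $w_0$ gives $\rho_0^2\asymp Z/(v(w_0)+w_0)$. Since $v>\sigma/2$,
$$\rho_0^3\lesssim Z,\qquad\sigma\rho_0^2\lesssim Z.\tag{4.6}$$

### 4.2. Dyadic decomposition

By the power series of $J_\nu$ and the Hankel asymptotics [DLMF, §10.17], we can write
$$\mathcal J(z)=e^{iz}j_+(z)+e^{-iz}j_-(z)\qquad(z\ge0).$$
Here $|(z\partial_z)^kj_\pm|\lesssim(1+z)^{(2-n)/2}$ if $n\ge2$, and $|(z\partial_z)^kj_\pm|\lesssim z^{1/2}$ if $n=1$.

A smooth dyadic partition of unity writes (4.1) as a sum, over both signs and $W\in2^{\mathbb Z}$, of the integrals
$$T_W^\pm=\int_{W/2}^{2W}e^{i(\Theta(w)\pm\rho w)}b_W^\pm(w)\,dw .$$
The amplitudes belong to $C_c^\infty((W/2,2W))$. By Lemma 7(a) they satisfy, uniformly in $\varepsilon$,
$$|\partial^kb_W^\pm|\lesssim B_WW^{-k},\qquad B_W=\begin{cases}W^{n-2}(1+\rho W)^{(2-n)/2},&n\ge2,\\(\rho/W)^{1/2},&n=1.\end{cases}$$

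Call $W$ *stationary* if $\rho/2\le\Theta'(w)\le2\rho$ for some $w\in[W/2,2W]$.

### 4.3. Nonstationary terms

Consider $T_W^+$ for any $W$, or $T_W^-$ for nonstationary $W$. On the interval of integration,
$$|\Theta'\pm\rho|\ge(\Theta'+\rho)/3\gtrsim W+\rho .$$
By (4.3), $|\partial^k(\Theta'\pm\rho)^{-1}|\lesssim W^{-k}(W+\rho)^{-1}$.

Put $\Lambda_W=W(W+\rho)$ and $\beta=\max(n-1,1)/2$, so that $WB_W\le\Lambda_W^\beta$. The trivial bound and $N$ integrations by parts give
$$|T_W^\pm|\lesssim\Lambda_W^\beta\min(1,\Lambda_W^{-N}).$$
Take $N>\beta$. Since $\Lambda_{2W}\ge2\Lambda_W$, these terms sum to $O(1)$.

### 4.4. Stationary terms

If $\rho/2\le\Theta'(w)\le2\rho$, then either $2w$ or $\psi'(w)$ lies in $[\rho/4,2\rho]$. By (4.3), each alternative confines $w$ to an interval whose endpoints have bounded ratio. So there are only $O(1)$ stationary $W$.

Fix one of them. By (4.3), $\Theta'\asymp\rho$ on $[W/2,2W]$ and $W\lesssim\rho$. Also $B_W\le(W/\rho)^{(n-2)/2}$.

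The set $[W/2,2W]\setminus I$ consists of at most two intervals. On them $|\Theta''|\gtrsim\rho/W$, by (4.5). By (4.2) with $k=2$, their contribution to $T_W^-$ is
$$\lesssim B_W(W/\rho)^{1/2}\le(W/\rho)^{(n-1)/2}\lesssim1.$$

It remains to treat $J=[W/2,2W]\cap I$. If $J$ is nonempty, then $W\asymp\rho\asymp\rho_0$ by (4.4), so $B_W\lesssim1$. By (4.4) and (4.2) with $k=3$, the contribution of $J$ is $O(\rho_0^{1/3})$.

Put $d=|\rho/\rho_0-1|$, and suppose that $d^{-1/4}\le\rho_0^{1/3}$. By (4.4), on $I$ we have
$$|\Theta''(w)|\asymp\frac{|w-w_0|}{\rho_0},\qquad0\le\Theta'(w)-\rho_0\lesssim\frac{(w-w_0)^2}{\rho_0}.$$
Let $c_1>0$ be a small absolute constant.

* Where $|w-w_0|\le c_1\rho_0\sqrt d$, we have $|\Theta'-\rho|\ge d\rho_0/2$, and $\Theta'$ is monotone on each side of $w_0$.
* On the rest of $J$, we have $|\Theta''|\gtrsim\sqrt d$.

By (4.2) with $k=1$ and $k=2$, the contribution of $J$ is $\lesssim(d\rho_0)^{-1}+d^{-1/4}\le2d^{-1/4}$.

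Altogether,
$$|K_1^Z(x,y)|\lesssim1+\min\big\{\rho_0^{1/3},\,|\rho/\rho_0-1|^{-1/4}\big\}.$$
Define
$$\rho_c=|t|^{1/2}\rho_0\big(Z|t|^{1/2},\,\sigma|t|^{-1/2}\big).$$
Then (2.4) gives (1.3), and (4.6) gives (1.2). ∎

## 5. Proof of Theorem 4

In this section constants may depend on $n$, $Z$ and $\mu$. By duality we may assume $t>0$.

### 5.1. A pair of conjugate points

Let $U(z)=Z|z|^{-\mu}$. The Hamiltonian $|\xi|^2+U(z)$ has the radial trajectory $z=r(s)e_1$, where
$$\ddot r=2Z\mu\,r^{-\mu-1},\qquad r(0)=1,\qquad\dot r(0)=0.$$
The function $r$ is even, defined on all of $\mathbb R$, and at least $1$.

The Hessian of $U$ at $r(s)e_1$ is diagonal. Call its entries $u_j(s)$, and note that
$$u_1=Z\mu(\mu+1)r^{-\mu-2}>0.$$
Let $C_j$ and $S_j$ solve $\ddot y=-2u_jy$ with initial data $(y,\dot y)(0)=(1,0)$ and $(0,1)$ respectively. Their Wronskian is $1$.

The function $C_1$ is even, and it is strictly concave as long as it is positive. Hence there is $T>0$ with
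$$C_1(\pm T)=0 .$$

### 5.2. Scaling

Given large $t$, define $R$ and $h$ by
$$t=2TR^{1+\mu/2},\qquad h=R^{\mu/2-1}.$$
Then $R^2h\asymp t$ and $h^{1/6}\asymp t^{-\kappa}$.

Let $(\mathcal Df)(x)=R^{-n/2}f(x/R)$. Put $H^h=R^\mu\mathcal D^{-1}H\mathcal D$ and $P^h=\mathbf 1_{(0,\infty)}(H^h)$. Then
$$\mathcal D^{-1}e^{-itH}P\,\mathcal D=e^{-2iTH^h/h}P^h .$$

Fix $\chi\in C_c^\infty(\{z_1>0\})$ with $0\le\chi\le1$ and $\chi=1$ near the segment $\{r(s)e_1:|s|\le T\}$. By the assumption on $V$, on smooth functions supported in $\operatorname{supp}\chi$ we have
$$H^h=-h^2\Delta+U+V_h,\qquad\sup_{\operatorname{supp}\chi}|V_h|=o(h).\tag{5.1}$$

### 5.3. A squeezed Gaussian

Let $N\ge1$ be a large constant, chosen below. Put $\delta=Nh^{1/6}$, and take $h$ so small that $\delta\le1$. Set
$$Q_1=\delta^{-1}C_1+2i\delta S_1,\qquad Q_j=C_j+2iS_j\quad(j\ge2).$$
Then $\operatorname{Im}(\dot Q_j\overline{Q_j})=2$ for all $j$. For $|s|\le T$,
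$$\delta\lesssim|Q_1|\lesssim\delta^{-1},\qquad|Q_1(\pm T)|\asymp\delta,\qquad|Q_j|\asymp1\quad(j\ge2).\tag{5.2}$$

Write $\eta=z-r(s)e_1$ and $\mathcal S(s)=\int_0^s(\dot r^2/4-Zr^{-\mu})\,ds'$. With continuous branches of the square roots, define
$$\phi(s,z)=(\pi h)^{-n/4}\prod_jQ_j^{-1/2}\,\exp\Big[\frac ih\Big(\mathcal S+\frac{\dot r}2\eta_1+\sum_j\frac{\dot Q_j}{4Q_j}\eta_j^2\Big)\Big].$$

Let $U_2$ be the second-order Taylor polynomial of $U$ at $r(s)e_1$. Then
$$ih\,\partial_s\phi=(-h^2\Delta+U_2)\phi .$$
Indeed, the terms of order $0$, $1$ and $2$ in $\eta$ reduce to the equations for $\mathcal S$, $r$ and $Q_j$. The derivative of the prefactor cancels the Laplacian of the phase. Moreover,
$$|\phi|^2=\prod_j(\pi h|Q_j|^2)^{-1/2}\exp\Big(-\frac{\eta_j^2}{h|Q_j|^2}\Big).\tag{5.3}$$

So $\|\phi(s)\|_2=1$, and all widths of $\phi$ are $\lesssim h^{1/2}/\delta=h^{1/3}/N$. Since $|U-U_2|\lesssim|\eta|^3$ on $\operatorname{supp}\chi$,
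$$\|\chi(U-U_2)\phi\|_2\le ChN^{-3},$$
with $C$ independent of $N$ and $h$. On $\operatorname{supp}\nabla\chi$, both $\phi$ and $\nabla\phi$ are $O(h^\infty)$.

Put $f(s)=\chi\phi(s)$. By (5.1), uniformly for $|s|\le T$,
$$\|(ih\partial_s-H^h)f\|_2\le ChN^{-3}+o(h).$$
Duhamel's formula now gives
$$\|f(\pm T)-e^{\mp iTH^h/h}f(0)\|_2\le CTN^{-3}+o(1).\tag{5.4}$$

### 5.4. Conclusion

The function $\phi(0)$ is a real Gaussian centred at $e_1$, with widths between $h^{1/2}$ and $h^{1/3}$. Since $U(e_1)=Z$, (5.1) gives $\|(H^h-Z)f(0)\|_2\to0$. By the spectral theorem,
$$\|(1-P^h)f(0)\|_2\le Z^{-1}\|(H^h-Z)f(0)\|_2\to0 .$$
Also $\|f(0)\|_2\to1$.

Fix $N$ with $CTN^{-3}\le1/10$, and put $g_\pm=\mathcal Df(\pm T)$. By (5.4), for all large $t$,
$$|\langle g_+,e^{-itH}Pg_-\rangle|\ge\tfrac12.\tag{5.5}$$
By (5.2) and (5.3),
$$\|g_\pm\|_{p'}\lesssim(R^nh^{n/2}\delta)^{1/2-1/p}\asymp t^{(n/2-\kappa)(1/2-1/p)}.\tag{5.6}$$
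The theorem follows from (5.5), (5.6) and Hölder's inequality. ∎

## 6. Proofs of Theorem 1 and Corollary 3

**Proof of Theorem 1.** By (1.2), $(\rho_c^2/|t|)^{1/6}\lesssim(Z^2|t|)^{1/18}$. So (1.3) gives the upper bound for $p=\infty$. Interpolation with $L^2$ conservation gives it for all $p$.

For the lower bound, scaling gives
$$\|e^{-itH_Z}\|_{L^{p'}\to L^p}=|t|^{-\frac n2(1-\frac2p)}\,\mathcal N_p(Z^2|t|),\qquad\mathcal N_p(\lambda)=\|e^{-iH_{\sqrt\lambda}}\|_{L^{p'}\to L^p}.$$

Apply Theorem 4 to $H_1$ with $\mu=1$, so that $\kappa=1/18$. The hypothesis holds on the half-line too, since $x^{-2}=o(x^{-3/2})$. Here $P=1$, because the form of $H_1$ is strictly positive. We obtain a constant $\lambda_0$ such that
$$\mathcal N_p(\lambda)\gtrsim\lambda^{(1-2/p)/18}\qquad(\lambda\ge\lambda_0).$$

For $\lambda\le\lambda_0$, fix $f\in C_c^\infty(X)$ with $\|f\|_2=1$. By form boundedness, $Z\mapsto H_Z$ is continuous in the norm resolvent sense. So the unit vectors $e^{-iH_Z}f$, $0\le Z\le\sqrt{\lambda_0}$, form a compact subset of $L^2$. Hence there is a bounded set $B$ on which all of them have $L^2$ norm at least $1/2$. Hölder's inequality gives $\|e^{-iH_Z}f\|_p\ge\frac12|B|^{1/p-1/2}$. Thus $\mathcal N_p(\lambda)\gtrsim1$ for $\lambda\le\lambda_0$. ∎

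**Proof of Corollary 3.** (a) If $\rho\le\rho_c/2$, then (1.3) gives $|K_t|\lesssim|t|^{-n/2}$. Otherwise, by (1.2),
$$\Big(\frac{\rho_c^2}{|t|}\Big)^2\lesssim\frac{Z\rho^2}\sigma\le4Z\min(|x|,|y|).$$
In both cases
$$|K_t(x,y)|\lesssim|t|^{-n/2}\big(1+Z\min(|x|,|y|)\big)^{1/12},$$
which proves the estimate.

For sharpness we may take $Z=1$, by scaling. The function $g_-$ of §5 is supported where $|x|\asymp t^{2/3}$. By (5.5) and (5.6),
$$\|e^{-itH_1}g_-\|_\infty\gtrsim t^{-n/2+1/18}\|g_-\|_1 .$$
An estimate with weight $(1+|x|)^\alpha$ therefore forces $2\alpha/3\ge1/18$, that is, $\alpha\ge1/12$.

(b) Fix $t$, $x$ and $r=|y|$. Then $\sigma$ and $\rho_c$ are fixed. Let $\vartheta$ be the angle between $x$ and $y$, and put $u=\cos(\vartheta/2)\in[0,1]$. Then $\rho/\rho_c=\lambda u$ with $\lambda=2\sqrt{|x|r}/\rho_c$.

Surface measure on $S^{n-1}$ pushes forward to $C_nu^{n-2}(1-u^2)^{(n-3)/2}du$. This density is bounded if $n\ge3$, and lies in $L^s$ for every $s<2$ if $n=2$. Moreover, for $0\le\alpha<1$,
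$$\sup_{\lambda>0}\int_0^1|\lambda u-1|^{-\alpha}du=\sup_{\lambda>0}\frac1\lambda\int_0^\lambda|u-1|^{-\alpha}du<\infty .$$

Hence (1.3), together with Hölder's inequality when $n=2$, gives
$$\|K_t(x,r\,\cdot)\|_{L^{q'}(S^{n-1})}\lesssim_q|t|^{-n/2}.$$
This holds for $q'<4$ if $n\ge3$, and for $q'<2$ if $n=2$. Applying Hölder's inequality on each sphere and integrating in $r$ proves (b). ∎
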